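# Microscopic shape of the intermittent islands in the parabolic Anderson model with Bernoulli traps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the parabolic Anderson problem $\partial_tu=\Delta u+\xi u$ on $\mathbb Z^d$, $d\ge2$, for an i.i.d. potential with values $0$ and $-\infty$. The islands that carry the solution are known to be approximately Euclidean balls, of a radius $R$ that diverges with time. We prove that they are balls up to an error of a power of $\log R$, both under the annealed law and almost surely. Thus the surface fluctuation exponent is zero in every dimension. We deduce the second term of the Donsker–Varadhan asymptotics, of the Lifshitz tail and of the almost sure asymptotics of the total mass. All three are governed by one positive surface constant.

**Contents**

1. Introduction and main results
2. Strategy of the proof
3. A priori bounds
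4. Moving the boundary
5. Shape of the eigenfunction
6. Conditioning on the eigenvalue
7. The surface term
8. The almost sure picture

## 1. Introduction and main results

### 1.1. Main objective

Let $u$ solve
$$\partial_tu=\Delta u+\xi u\quad\text{on }(0,\infty)\times\mathbb Z^d,\qquad u(0,\cdot)=\delta_0,$$
where $\Delta f(x)=\sum_{y\sim x}[f(y)-f(x)]$ and $\xi$ is i.i.d., with law $\operatorname{Prob}$ and expectation $\langle\cdot\rangle$. Intermittency means that the total mass $U(t)=\sum_xu(t,x)$ comes from a few small islands. For double-exponential tails, Gärtner, König and Molchanov [15] showed that these islands have bounded size and, under a uniqueness assumption, described them site by site. Biskup, König and dos Santos [6] showed that one island suffices with high probability.

If the potential is bounded from above, the islands grow with time. Their shape has been known only up to errors that are a power of their radius. Our purpose is to determine it down to the logarithmic scale in the basic model of this class, that of hard traps.

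### 1.2. Assumptions and notation

Throughout, $d\ge2$ and
$$\operatorname{Prob}(\xi(0)=0)=1-\operatorname{Prob}(\xi(0)=-\infty)=p=e^{-\nu}\in(0,1).$$
Let $\mathcal O=\{\xi=-\infty\}$ be the set of traps, $X$ the random walk with generator $\Delta$, and $\tau_{\mathcal O}$ its entrance time into $\mathcal O$. Then
$$U(t)=\mathbb P_0(\tau_{\mathcal O}>t),\qquad\langle U(t)\rangle=\mathbb E_0\,p^{|X[0,t]|}.$$
The *annealed path measure* $\mathbf Q_t$ has density $p^{|X[0,t]|}/\langle U(t)\rangle$ with respect to $\mathbb P_0$.

We write $B(z,r)$ for Euclidean balls and $\square_r(x)$ for the lattice cube of radius $r$ around $x$. Let $\omega_d$ and $j^2$ be the volume and the principal Dirichlet eigenvalue of the unit ball, and put $\lambda_R=j^2/R^2$. Let $\Phi=\Phi_R$ be the smooth radial solution of $\Delta\Phi+\lambda_R\Phi=0$ in $\mathbb R^d$ with radial derivative $-1$ at $|x|=R$, and let $\Phi^+=\Phi\mathbf 1_{B(0,R)}$. By Rellich's identity,
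$$m=m_R:=\int(\Phi^+)^2=\frac{d\,\omega_dR^d}{2\lambda_R}.$$
The annealed radius $R_t$ is defined by $t=\nu m_{R_t}$. This radius and the almost sure radius are
$$R_t=\Big(\frac{2j^2t}{d\nu\omega_d}\Big)^{1/(d+2)},\qquad\rho_t=\Big(\frac{d\log t}{\nu\omega_d}\Big)^{1/d}.$$

### 1.3. Earlier work

The leading term of $\log\langle U(t)\rangle$ is due to Donsker and Varadhan [14]. That of $\log U(t)$ is due to Sznitman for Brownian motion (see [19]) and to Antal [2] on the lattice. Annealed confinement to a ball was proved by Sznitman (see [19]) and Bolthausen [7] for $d=2$, and by Povel [18] for Brownian motion with $d\ge3$.

The sharpest results concern the discrete-time walk. By Berestycki and Cerf [4] and Ding, Fukushima, Sun and Xu [11], the annealed range lies between balls of radii $R\pm R^{1-\varepsilon}$ for some $\varepsilon>0$. It is also shown in [11] that its boundary has at most $R^{d-1}\log^6R$ sites. For the quenched law, Ding and Xu [13] proved localization in a single ball, and [12] shows that this ball is free of traps.

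In [13, Section 1.4], the size of the surface fluctuations is posed as an open problem, with no prediction for the exponent even for $d=2$. A correction of surface order to the Donsker–Varadhan formula was predicted by Lubensky [17].

### 1.4. Our results

The constants $a,c,\kappa,\sigma\in(0,\infty)$ below depend only on $d$ and $p$.

**Theorem 1.1.** *For large $t$, with $\mathbf Q_t$-probability at least $1-e^{-c\log^2t}$, there is $z\in\mathbb R^d$ such that*
$$B(z,R_t-\log^at)\cap\mathbb Z^d\subset X[0,t]\subset B(z,R_t+\log^at).$$

Let $\mathcal N$ be the integrated density of states of $-\Delta-\xi$.

**Theorem 1.2.** *As $t\to\infty$ and $R\to\infty$,*
$$\log\langle U(t)\rangle=-\Big(1+\frac d2\Big)\nu\omega_dR_t^d+\sigma R_t^{d-1}+O(R_t^{d-1-\kappa}),\tag{1.1}$$
$$\log\mathcal N(j^2/R^2)=-\nu\omega_dR^d+\sigma R^{d-1}+O(R^{d-1-\kappa}).\tag{1.2}$$

**Theorem 1.3.** *Let $p$ exceed the critical value of site percolation, and put $h_t=(\log\log t)^a$. There are random sets $\Gamma_t\subset\mathbb R^d$ such that, almost surely on the event that $0$ lies in the infinite trap-free cluster, the following hold as $t\to\infty$.*

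(i) *We have $|\Gamma_t|\le e^{h_t}$, and the balls $B(z,\rho_t+h_t)$, $z\in\Gamma_t$, carry the mass $(1-o(1))U(t)$ of $u(t,\cdot)$.*

(ii) *For $z\in\Gamma_t$, the ball $B(z,\rho_t-h_t)$ has no trap, whereas every cube of side $h_t$ in $B(z,\rho_t^2)\setminus B(z,\rho_t+h_t)$ has one.*

(iii) $\displaystyle\frac1t\log U(t)=-j^2\Big(\rho_t+\frac{\sigma}{d\nu\omega_d}+O(\rho_t^{-\kappa})\Big)^{-2}.$

The constant $\sigma$ is the limit of the finite-volume expressions (7.3). We have not tried to optimize $a$, $\kappa$ or the size of $\Gamma_t$.

## 2. Strategy of the proof

The guiding idea is as follows. Suppose that the boundary of an island has a bump of height $h$ and width $r$. Translating this piece of the boundary by one lattice unit, with its microscopic structure intact, gains energy of order $hr^{d-2}$. The lattice exacts a price only along the rim of the piece, and this price is $r^{d-2}$ up to logarithms. Hence $h$ should be at most a power of a logarithm.

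To make this rigorous, we treat the eigenfunction as an approximate solution of the free boundary problem of Alt and Caffarelli [1]. Comparison of modified trap configurations is also a main tool in [11, 12].

### 2.1. Stable configurations

Let $R$ be large and $t=\nu m$. We work on a torus $\mathbb T$ of side $N\in[R^{10d},R^{20d}]$. Put
$$L=\log^kR,\qquad\gamma=\frac{d-2}{d-1},$$
where $k=2$ except in Section 8, where $k$ is a larger constant. The letters $C,c$ denote positive constants, and $K$ denotes a fixed power of $\log R$. All may change from line to line. We ignore integer parts.

Let $\mathcal E(\psi)=\sum_{\text{edges}}(\nabla\psi)^2$ and $\mathcal R(\psi)=\mathcal E(\psi)/\|\psi\|_2^2$. Let $\lambda$ be the minimum of $\mathcal R$ over functions on $\mathbb T$ vanishing on $\mathcal O$, and let $\phi\ge0$ be a minimizer with $\|\phi\|_2^2=m$. Put
$$Q(\psi)=\mathcal E(\psi)-\lambda\|\psi\|_2^2,\qquad\Pi(E)=\operatorname{Prob}(\lambda\le E),\qquad G(y)=\nu^{-1}\log\Pi(y/m)-y.$$

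A *move* consists of sets $A\subset D$ and $D'$ and a bijection $S:\mathbb T\setminus D\to\mathbb T\setminus D'$. We use two kinds, each with a *complexity* $\mathfrak c$.

* *Resampling.* Here $D=D'$ is a cube, $\mathbb T$ or $\varnothing$, the map $S$ is the identity, and $A$ is arbitrary. The complexity is the number of edges between $A$ and $D\setminus A$.
* *Shifting columns.* Let $e$ be a lattice unit vector, $\ell<N$, and $D'$ a subset of a hyperplane orthogonal to $e$. The map $S$ translates the sets $D'+ie$, $0\le i<\ell$, by $e$ and fixes all other sites. Here $D=D'+\ell e$ and $A\in\{\varnothing,D\}$. The complexity is the edge perimeter of $D'$ in its hyperplane.

A function $\psi$ is *compatible* with a move if $A$ has no trap and $\psi=0$ on $S(\mathcal O\setminus D)$. We then put
$$V=|A|-|D'\cap\operatorname{supp}\psi|.$$

A *tolerance* is a nondecreasing function $\Theta\ge0$ with $\Theta(x)\le K(1+x)^\gamma$ for $0\le x\le N^d$. We call $\xi$ *$\Theta$-stable* if, for all moves and all compatible $\psi$,
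$$Q(\psi)\ge\frac{\|\psi\|_2^2}{m}\big[V-L(1+\mathfrak c)-\Theta(|V|)\big].\tag{2.1}$$
We call $y\ge0$ *$\Theta$-supported* if $\Theta$ is a $\frac12$-Lipschitz tolerance and $G(y')\le G(y)+\Theta(|y'-y|)$ for all $y'\ge0$.

**Proposition 2.1.** *Let $E\ge0$. Outside an event of probability at most $e^{-\nu L/3}\Pi(E)$, all moves and all compatible $\psi\ne0$ satisfy*
$$\Pi(\mathcal R(\psi))\ge\Pi(E)\,e^{\nu[V-L(1+\mathfrak c)/2]}.\tag{2.2}$$
*If, in addition, $mE$ is $\Theta$-supported and $\lambda\le E$, then $\xi$ is $2\Theta$-stable and $m(E-\lambda)\le K$.*

*Proof.* Fix a move. Define $\xi'$ by $\xi'\circ S=\xi$ and by independent fresh values on $D'$. It has the law of $\xi$. Let $Y$ be the conditional expectation of $1/\Pi(\lambda(\xi'))$ given $\xi$ outside $D$. Since $\Pi(0)=p^{N^d}$, we have $\langle Y\rangle\le1+\nu N^d$.

Requiring $D'\cap\operatorname{supp}\psi$ to be trap-free in $\xi'$ gives
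$$Y\ge p^{|D'\cap\operatorname{supp}\psi|}/\Pi(\mathcal R(\psi)).$$
So if (2.2) fails, then $A$ is trap-free and $Y>p^{|A|}e^{\nu L(1+\mathfrak c)/2}/\Pi(E)$. These two events are independent. By Markov's inequality their intersection has probability at most $(1+\nu N^d)e^{-\nu L(1+\mathfrak c)/2}\Pi(E)$. There are at most $N^{C(1+\mathfrak c)}$ moves of complexity $\mathfrak c$, so the first assertion follows.

If $mE$ is $\Theta$-supported, (2.2) shows that $x=m(\mathcal R(\psi)-E)$ satisfies $x+\Theta(|x|)\ge V-L(1+\mathfrak c)/2$. Since $\Theta$ is $\frac12$-Lipschitz, $x\ge V-L(1+\mathfrak c)-2\Theta(|V|)$. This gives stability. For the last assertion take $D=\varnothing$ and $\psi=\phi$. ∎

The main step is deterministic.

**Proposition 2.2.** *Let $\Theta$ be a tolerance. There is a power $h_*\ge L$ of $\log R$ such that, for large $R$, every $\Theta$-stable configuration has a center $z$ with the following properties.*

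(i) *$|\phi-\Phi^+(\cdot-z)|\le h_*$ everywhere, and $\phi\le N^{-10d}$ outside $B(z,R+h_*)$.*

(ii) *$B(z,R-h_*)$ has no trap, and every cube of side $h_*$ outside $B(z,R+h_*)$ has one.*

(iii) *$|\lambda-\lambda_R|\le h_*R^{-3}$.*

For the almost sure results we must condition on a prescribed eigenvalue.

**Proposition 2.3.** *For large $R$, the point $m\lambda_R$ is $\Theta$-supported for some tolerance $\Theta$, and $\max G-G(m\lambda_R)\le KR^{d-2}$.*

We also need three standard facts. Write $\lambda(D)$ for the principal Dirichlet eigenvalue of $-\Delta$ in $D\setminus\mathcal O$.

**Lemma 2.4.** (a) *If $D$ is a cube or $\mathbb T$, then $\lambda(D)\ge\min_{x\in D}\lambda(\square_\ell(x))-C\ell^{-2}$.*

(b) *If $D$ is a cube of side at least $s$ whose subcubes of side $s$ all contain a trap, then $\lambda(D)\ge cs^{-d-1}$.*

(c) *If $\lambda(\square_\ell(x))\ge E+g$ with $E,g\in(0,1]$, and $\tau$ is the exit time from $\square_\ell(x)$, then*
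$$\mathbb E_x[e^{E\tau};\tau<\tau_{\mathcal O}]\le C\ell^dg^{-1}e^{-cg\ell}.$$
*The same bound holds for $|\psi(x)|/\|\psi\|_\infty$ if $\psi$ is an eigenfunction with eigenvalue at most $E$.*

*Proof.* Part (a) is [5, Lemma 4.6], whose partition-of-unity proof also works on $\mathbb T$. For (b), join each site to a trap in its subcube and use the Cauchy–Schwarz inequality. For (c), combine $\mathbb P_x(\tau\le c\ell)\le e^{-\ell}$ with $\mathbb P_x(\tau\wedge\tau_{\mathcal O}>s)\le C\ell^de^{-(E+g)s}$. Optional stopping gives the bound on $\psi$. ∎

### 2.2. Proof of Theorem 1.1

For any event $\mathcal B$,
$$\langle e^{-t\lambda};\mathcal B\rangle=\nu\int_0^\infty e^{-\nu y}\operatorname{Prob}(m\lambda\le y,\mathcal B)\,dy.$$
We have $G(y)\le-y$, and emptying a ball shows that $\max G\ge-CR^d$. Every $y$ with $G(y)\ge\max G-L$ is $L$-supported. Call $\xi$ *regular* if it satisfies the conclusion of Proposition 2.2. Propositions 2.1 and 2.2 give
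$$e^{\nu\max G}\le\langle e^{-t\lambda}\rangle\le CR^de^{\nu\max G},\qquad\langle e^{-t\lambda};\xi\text{ not regular}\rangle\le e^{-cL}\langle e^{-t\lambda}\rangle.\tag{2.3}$$

Run the walk on $\mathbb T$ from a uniformly chosen point. Its averaged survival probability lies between $N^{-d}\langle e^{-t\lambda}\rangle$ and $\langle e^{-t\lambda}\rangle$. The probability of making $N/2$ jumps by time $t$ is at most $e^{-N/2}$. Hence
$$\log\langle U(t)\rangle=\log\langle e^{-t\lambda}\rangle+O(\log R),\tag{2.4}$$
and it suffices to study the joint law of $(\xi,X)$ on $\mathbb T$ conditioned on survival. Under this law $\xi$ is regular with probability $1-O(e^{-cL})$, which we call high probability.

Fix a regular $\xi$. For all $x$ and $s$ we have $\mathbb P_x(\tau_{\mathcal O}>s)\le N^de^{-\lambda s}$. Put $h_1=3dh_*^{d+3}$ and let $y\notin B(z,R+h_1)$. Lemma 2.4(b),(c) with $\ell=h_*^{d+3}$, and the Markov property at time $\tau$, give
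$$\mathbb P_y(\tau_{\mathcal O}>s)\le e^{-\lambda s-h_*},\qquad s\ge t/3.$$
Split according to the unit time interval containing the first visit to such a site. The probability of a visit during $[0,t/2]$ and survival until $t$ is then at most $CtN^de^{-\lambda t-h_*}$. Time reversal handles $[t/2,t]$. So with high probability the range lies in a ball $B(z',R+h_1)$, whose center $z'$ we choose as a function of $X$.

Given $X$, the potential off the range is i.i.d. Hence, with high probability, every cube of side $h_*$ that misses the range has a trap. Since $B(z,R-h_*)$ has none, $|z-z'|\le Ch_1$. Thus $B(z',R-Ch_1)$ is trap-free with high probability. If the range does not cover this ball, the ball has a trap with conditional probability at least $1-p$. So it is covered with high probability. ∎

Proposition 2.2 is proved in Sections 3–5 and Proposition 2.3 in Section 6. Theorems 1.2 and 1.3 are proved in Sections 7 and 8.

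## 3. A priori bounds

In Sections 3–5, $\xi$ is $\Theta$-stable. Choose $\Lambda\ge L$ such that $\Theta(x)\le x+\Lambda$ on $[0,N^d]$. Since $\gamma<1$, we may take $\Lambda\le K$. We track $\Lambda$ in Lemmas 3.1 and 4.1 for use in Section 6.

### 3.1. Gradient bounds

Let $|D^i\phi|(x)$ be the largest absolute value of an $i$-th difference of $\phi$ in $\square_3(x)$.

**Lemma 3.1.** (a) *$\lambda\le CR^{-2}$, $\phi\le CR$ and $|D\phi|\le C\Lambda$.*

(b) *Let $\Lambda\le r\le R$, $M\ge1$ and $\phi\le Mr$ in $\square_{8r}(x)$. Then $\sum_{\square_r(x)}|D\phi|^2\le CM^2r^d$ and*
$$|\phi(y)-\phi(y')|\le CM(r|y-y'|)^{1/2}+K,\qquad y,y'\in\square_r(x).$$

(c) *Let $1\le r\le R$ and $\delta=r\wedge(1+\operatorname{dist}(\cdot,\mathcal O))$. Summing over any cube of radius $Cr$,*
$$\sum\Big[\frac{|D\phi|^2}{1+\phi}+\frac{|D\phi|^2}{\delta}+\delta|D^2\phi|^2\Big]\le\Lambda^Cr^{d-1}.\tag{3.1}$$

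*Proof.* Resampling $\mathbb T$ with $A=\varnothing$ and $\psi=\Phi^+$ gives $m\lambda\le CR^d$. Since $\phi\le e^{\lambda R^2}e^{R^2\Delta}\phi$, the heat kernel bound gives $\phi\le CR^{-d/2}\sqrt m\le CR$.

We now use harmonic replacement, as is usual for almost minimizers [1, 9]. For $s\le4R$, let $\psi_s$ be harmonic in $\square_s(y)$ and equal to $\phi$ elsewhere. Then $Q(\psi_s)\le-\mathcal E(\phi-\psi_s)+Cs^d$ and $\|\psi_s\|_2^2\le Cm$. So (2.1) yields
$$\mathcal E(\phi-\psi_s)\le C(s^d+\Lambda).$$
By the interior gradient estimate for harmonic functions,
$$|\nabla(\psi_{2s}-\psi_s)|\le C(1+\Lambda s^{-d})^{1/2}\quad\text{in }\square_{s/2}(y).$$
Summing over dyadic $s\le R$ gives $|\nabla\phi|\le C(\log R+\sqrt\Lambda)$, which proves (a).

In the setting of (b), we have $|\nabla\psi_{4r}|\le CM$ in $\square_{2r}(y)$. The same summation bounds the mean of $|\nabla\phi|^2$ over $\square_s(y)$ by $C(M+\log(r/s))^2$ for $\Lambda\le s\le r$. Poincaré's inequality on dyadic cubes, with (a) below the scale $\Lambda$, proves (b).

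For (c), let $\chi$ be a cutoff on the scale $r$ that equals $1$ on a larger cube. Test the eigenvalue equation with $\chi\log(1+\phi)$, which vanishes on $\mathcal O$. Writing a bar for the mean over an edge, we get
$$\sum\bar\chi\,\nabla\phi\,\nabla\log(1+\phi)\le C\Lambda r^{d-1}\log R.$$
With (a), this bounds the first term of (3.1). It also bounds the second, since $1+\phi\le C\Lambda(1+\operatorname{dist}(\cdot,\mathcal O))$.

For the third term, let $q$ be a first difference of $\phi$ and $\zeta=\chi(\sqrt\delta-2)^+$. Since $(\Delta+\lambda)q=0$ on $\operatorname{supp}\zeta$,
$$\mathcal E(\zeta q)=\lambda\|\zeta q\|_2^2+\sum_{\text{edges }xy}q(x)q(y)(\nabla\zeta)^2.$$
As $|\nabla\zeta|^2\le C/\delta$, the bound on the second term shows that this is at most $\Lambda^Cr^{d-1}$. This controls $\delta|\nabla q|^2$ where $\delta\ge16$. Elsewhere the second term controls it directly. ∎

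### 3.2. Almost minimality

Put $H=6dL$. Let $\mathcal E_D$ be the part of $\mathcal E$ coming from edges inside $D$.

**Lemma 3.2.** *If $D$ is a cube or $\mathbb T$, there is a trap-free $A\subset D$ with*
$$|A|-2L\mathfrak c\ge|\{\phi\ge H\}\cap D|-\mathcal E_D(\phi\wedge H).$$

*Proof.* Let $g=\phi\wedge H$ and $W=g^2/H^2$. On an edge $xy$ with $g(x)>g(y)$,
$$2L|\nabla W|=\frac{2L}{H^2}\big(2g(y)|\nabla g|+|\nabla g|^2\big)\le\frac{W(y)}{2d}+|\nabla g|^2,$$
and $\phi(y)<H$. Hence $\sum_DW-2L\sum_D|\nabla W|$ is at least the claimed right-hand side. This expression is the average of $|A|-2L\mathfrak c$ over the sets $A=\{W>s\}\cap D$, $s\in(0,1)$. ∎

Let $\hat\phi$ be the piecewise affine interpolation of $\phi$ on the standard triangulation of each unit cube into $d!$ simplices. Its partial derivatives are differences of $\phi$, and $\int|\nabla\hat\phi|^2=\mathcal E(\phi)$. Define
$$v=(\hat\phi-H-d\max|\nabla\phi|)^+.$$
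Then $|v-\hat\phi|\le C\Lambda$. Wherever $v>0$, we have $\phi\ge H$ at all vertices of the surrounding unit cube. Put
$$J(g)=\int\big(|\nabla g|^2-\lambda g^2+\mathbf 1_{\{g>0\}}\big).$$

**Lemma 3.3.** *Let $0\le g\in H^1$ equal $v$ outside a cube of side $r\in[1,R]$, and let $|g-v|\le b\le R$. Then*
$$J(v)\le J(g)+Kr^{d-1}+C\frac bR\,|\{v>0\}\triangle\{g>0\}|.$$

*Proof.* Let $D$ be a slightly larger lattice cube. For $y\in[0,1)^d$, let $\psi_y=g(\cdot+y)$ in $D$ and $\psi_y=\phi$ elsewhere. Jensen's inequality and Lemma 3.1(a) give
$$\int Q(\psi_y)\,dy\le\int(|\nabla g|^2-\lambda g^2)-\int(|\nabla v|^2-\lambda v^2)+Kr^{d-1}.$$

Resample $D$ with the set $A$ of Lemma 3.2. We have $\mathcal E_D(\phi\wedge H)\le Kr^{d-1}$ by (3.1), and $\Theta(|V|)\le Kr^{d-1}$ because $d\gamma\le d-1$. So the bracket in (2.1) is at least $V_y-Kr^{d-1}$, where
$$V_y=\sum_{x\in D}\big(\mathbf 1_{\{v(x+y)>0\}}-\mathbf 1_{\{g(x+y)>0\}}\big).$$
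Also $|\|\psi_y\|_2^2/m-1|\le(Cb+K)/R$. Now integrate (2.1) over $y$. ∎

By a *minimizer* we mean a nonnegative function that minimizes $\int(|\nabla g|^2+\mathbf 1_{\{g>0\}})$ under compactly supported perturbations. We use two known facts; see [1, 10] and [20, Chapters 4, 7, 8].

* **(N)** There is $c_1>0$ such that a minimizer in $B(0,1)$ which is bounded by $c_1$ vanishes in $B(0,1/2)$.
* **(F)** There are $\varepsilon,\alpha,C>0$ with the following property. Let $g$ be a minimizer in $B(0,1)$ with $0\in\partial\{g>0\}$ and $(y\cdot n-\varepsilon)^+\le g(y)\le(y\cdot n+\varepsilon)^+$ for a unit vector $n$. Then $|g(y)-(y\cdot n')^+|\le C|y|^{1+\alpha}$ for some unit vector $n'$.

**Lemma 3.4.** *Consider a sequence of stable configurations with $R\to\infty$, points $x$ and radii $r=o(R)$ with $r\ge K$, for a suitable $K$. If the functions $v_r=v(x+r\,\cdot)/r$ are locally bounded in a ball or in $\mathbb R^d$, then a subsequence converges there locally uniformly to a minimizer.*

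*Proof.* By Lemma 3.1(b), a subsequence converges locally uniformly and weakly in $H^1_{\rm loc}$ to some $v_\infty$. Let $g$ be a bounded competitor that equals $v_\infty$ outside a compact subset of a smaller ball $B$. Choose a cutoff $\chi\in C_c^\infty(B)$ equal to $1$ on that subset.

As in [1], use the competitor $(v_r+g-v_\infty-\chi(v_r-v_\infty))^+$ in Lemma 3.3. After division by $r^d$, the error terms and the $\lambda$-terms tend to zero. Weak convergence and $(1-\chi)^2\le1$ give
$$\int_B(|\nabla v_\infty|^2+\mathbf 1_{\{v_\infty>0\}})\le\int_B(|\nabla g|^2+\mathbf 1_{\{g>0\}})+|B\cap\{\chi<1\}|.$$
The last term can be made arbitrarily small. ∎

### 3.3. The macroscopic ball

Fix a smooth, radial, radially nonincreasing probability density $\vartheta$ supported in $B(0,1/2)$.

**Lemma 3.5.** *We have $|\int v^2-m|\le KR^{d+1}$. Moreover, there is $z$ such that, uniformly over stable configurations,*
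$$\|\hat\phi-\Phi^+(\cdot-z)\|_\infty=o(R),\qquad\int v(x)\,\nabla\vartheta\Big(\frac{x-z}R\Big)dx=0.\tag{3.2}$$

*Proof.* Let the trap-free set $A\subset\mathbb T$ maximize $|A|-2L\mathfrak c$, and call the maximum $I\ge0$. Then $|A|-L\mathfrak c\ge|A|/2$. Resampling $\mathbb T$ with $\psi=\Phi^+$ shows first that $|A|\le CR^d$, and then that
$$m\lambda+I\le(1+d/2+o(1))\,\omega_dR^d.\tag{3.3}$$

Partition $\mathbb T$ into boxes with sides between $8dL$ and $16dL$. The trap-free boxes have total volume at most $2I\le CR^d$. On the other boxes, $\sum\phi^2\le K\mathcal E(\phi)\le KR^d$. With Lemma 3.1(a), this proves the first assertion.

By Lemma 3.2 and the inequality $\mathcal E(\phi)\ge\mathcal E((\phi-H)^+)+\mathcal E(\phi\wedge H)$, the left-hand side of (3.3) is at least
$$\mathcal E((\phi-H)^+)+|\{\phi\ge H\}|\ge\int|\nabla v|^2+|\{v>0\}|.$$
In particular, $v$ is supported in at most $CR^d\ll N$ unit cubes, so it can be lifted to $\mathbb R^d$.

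The function $s\mapsto m\lambda_s+\omega_ds^d$ has its unique minimum $(1+d/2)\omega_dR^d$ at $s=R$. Thus $\{v>0\}$ has volume $(1+o(1))\omega_dR^d$ and is asymptotically optimal in the Faber–Krahn inequality. By [8], the scale-invariant Faber–Krahn deficit dominates the squared relative volume distance to a ball. So $\{v>0\}$ differs from a ball of radius $R$ by a set of volume $o(R^d)$.

After centering and rescaling, Rellich's theorem and Sobolev's inequality show that $v$ converges in $L^2$, necessarily to $\Phi_1^+$. By Lemma 3.1(b), the convergence is uniform. Finally, let $z$ maximize the convolution of $v$ with $\vartheta(\cdot/R)$. This point is within $o(R)$ of the center of the ball and satisfies (3.2). ∎

We take $z$ as the origin. Let $h_0$ be a power of $\log R$ which exceeds $K\log^3R$ for each of the finitely many $K$ in Sections 3–5. None of these depends on $h_0$. Define
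$$h=h_0\vee\|\hat\phi-\Phi^+\|_\infty=o(R).$$

**Lemma 3.6.** *For a suitable constant $C_1$ and $\bar h=C_1h$, the following hold.*

(a) *$B(0,R-\bar h/2)$ is trap-free, and $v>0$ there.*

(b) *Outside $B(0,R+\bar h/2)$, we have $\phi\le N^{-10d}$ and $v=0$, and every cube of side $h_0$ has a trap.*

(c) *$|v-\Phi|<\bar h$ on $\{v>0\}$, and $|\lambda-\lambda_R|\le ChR^{-3}$.*

*Proof.* Part (a) is immediate.

By Lemma 3.4 and (N), arguing by contradiction, the following holds for $K\le r\le cR$: if $v\le c_1r$ in $B(x,r)$, then $v\le c_1r/2$ in $B(x,r/2)$. Iterating from $r=h/c_1$ gives $\phi\le K$ outside $B(0,R+h/c_1)$.

Let $D$ be a trap-free cube of side $r\le R$ in this region. Apply (2.1) with $A=D$ and $\psi=\phi\mathbf 1_{D^c}$. It gives $r^d\le Kr^{d-1}$, so $r\le K$. Lemma 2.4(b),(c) now shows that $\phi\le N^{C}e^{-h/K}$ at a further distance $Ch$. This proves (b) and, for large $C_1$, the first part of (c).

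Finally, $(\Delta+\lambda_R)\Phi=O(R^{-3})$ on the lattice. Test this and $(\Delta+\lambda)\phi=0$ with $\vartheta(\cdot/R)$, sum by parts and subtract. We get $|\lambda-\lambda_R|R^{d+1}\le ChR^{d-2}$. ∎

To prove Proposition 2.2, it remains to show that $h=h_0$ for large $R$.

## 4. Moving the boundary

Let $R'=R-\bar h$ and $B'=B(0,R')$. Fix $x_0\in\partial B'$, a lattice unit vector $e$ with $x_0\cdot e\ge R'/\sqrt d$, and $r\in[\bar h,c_0R]$. Write $x'$ for the component of $x$ orthogonal to $e$, and put
$$Z=\{|x'-x_0'|\le2r,\ |(x-x_0)\cdot e|\le4C_2r\}.$$
We choose $C_2$ large and then $c_0$ small, so that two properties hold. First, $|\partial_e\Phi|\ge c$ on $Z$. Second, the shell $R-\bar h\le|x|\le R+\bar h$ meets $Z$ only where $|(x-x_0)\cdot e|\le C_2r$.

A *displacement* is a function
$$\eta(x)=\eta_0(x')\chi(x).$$
Here $\eta_0$ is smooth and supported in $\{|x'-x_0'|\le2r\}$, with $|\nabla^i\eta_0|\le Cr^{-i}$ for $i\le2$. The cutoff $\chi$ is a fixed smooth function of $(x-x_0)\cdot e/r$. It equals $1$ on $[-2C_2,2C_2]$ and vanishes outside $(-3C_2,3C_2)$. Put
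$$I(\eta)=\int\big[(|\nabla v|^2-\lambda v^2)\,\partial_e\eta-2\,\partial_ev\,\nabla v\cdot\nabla\eta\big].$$

**Lemma 4.1.** *Let $0\le\eta_0\le1$. For $s\in(0,1)$, let $n_s$ be the number of lattice lines parallel to $e$ on which $\eta_0>s$. There are column shifts of complexity $\mathfrak c_s$ and compatible functions $\psi_s^\pm$ such that*
$$V=\mp n_s,\qquad\int_0^1\mathfrak c_s\,ds\le Cr^{d-2},\qquad\Big|\frac{\|\psi_s^\pm\|_2^2}m-1\Big|\le\frac{\Lambda^C}R,$$
$$\int_0^1Q(\psi_s^\pm)\,ds\le\pm I(\eta)+\Lambda^Cr^{d-2}.\tag{4.1}$$

*Proof.* Shift the parts in $Z$ of these $n_s$ lines by $\pm e$. For the outward shift take $A=\varnothing$. For the inward shift take $A=D$, the set of inner ends, which is trap-free. The bound on $\mathfrak c_s$ is the discrete coarea formula.

The test function has to follow the traps exactly, but it should be smooth away from them. Let $\delta$ be as in Lemma 3.1(c), put $\theta=(\delta-2)^+/r$, and define
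$$a_s(x)=\chi(x)\int_0^1\mathbf 1\{\operatorname{frac}(s+\theta(x)y)<\eta_0(x')\}\,dy.$$
Within distance $1$ of a trap, $a_s=\chi\mathbf 1\{\eta_0>s\}$.

If $(\eta_0,\theta)$ changes by $\epsilon$, the integral changes by at most $C\epsilon$ in $L^1(ds)$ and by at most $C\epsilon/\theta$ uniformly in $s$. Hence
$$\int_0^1a_s\,ds=\eta,\qquad\int_0^1|\nabla a_s|\,ds\le\frac Cr,\qquad\int_0^1|\nabla a_s|^2ds\le\frac C{r\delta}.\tag{4.2}$$

Let $\phi^\circ=\phi\mathbf 1_{B(0,R+\bar h)}$ and
$$\psi_s^\pm=(1-a_s)\phi^\circ+a_s\,\phi^\circ(\cdot\mp e).$$
At a trap that is not moved, $a_s=0$. If a trap is moved to $y$, then either $a_s(y)=1$, or $\phi^\circ$ vanishes at $y$ and its neighbors. So $\psi_s^\pm$ is compatible. It is positive at the inner ends and zero at the outer ends, whence $V=\mp n_s$. The bound on its norm follows from Lemma 3.1(a).

By Lemma 3.6(b), we may replace $\phi^\circ$ by $\phi$ in proving (4.1). Put $\tilde\phi=\phi(\cdot\mp e)$ and $q=\tilde\phi-\phi$. On each edge,
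$$\nabla\psi=(1-\bar a)\nabla\phi+\bar a\nabla\tilde\phi+\bar q\nabla a.$$
By convexity,
$$(\nabla\psi)^2\le(1-\bar a)(\nabla\phi)^2+\bar a(\nabla\tilde\phi)^2+2\bar q\,\nabla\phi\,\nabla a+2|\bar q\,\nabla q\,\nabla a|+\bar q^2(\nabla a)^2.$$
Also $\psi^2\ge(1-a)\phi^2+a\tilde\phi^2-q^2$.

Sum these inequalities and integrate over $s$. By (4.2), (3.1) and the Cauchy–Schwarz inequality, the last two gradient terms contribute at most $\Lambda^Cr^{d-2}$. So does $\lambda\sum_Zq^2$. The remaining terms are affine in $a$. Since $Q(\phi)=0$, they give
$$\sum\bar\eta\,[(\nabla\tilde\phi)^2-(\nabla\phi)^2]-\lambda\sum\eta\,(\tilde\phi^2-\phi^2)+2\sum\bar q\,\nabla\phi\,\nabla\eta.$$

In the first two sums, move the shift onto $\eta$. Then replace all three sums by the corresponding integrals of $\hat\phi$. The error is at most
$$\frac Cr\sum|D\phi||D^2\phi|+C\Lambda^2r^{d-2}\le\Lambda^Cr^{d-2},$$
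where the sum runs over a neighborhood of $Z$. Replacing $\hat\phi$ by $v$ costs the same amount, by the first term of (3.1). The result is $\pm I(\eta)$. ∎

**Corollary 4.2.** *Every displacement satisfies $|I(\eta)+\int\eta_0\,dx'|\le Kr^{d-2}$.*

*Proof.* By linearity we may assume $0\le\eta_0\le1$. Apply (2.1) to $\psi_s^\pm$ and integrate over $s$. Use $\Theta(n_s)\le Kr^{d-2}$ and $\int_0^1n_s\,ds=\int\eta_0\,dx'+O(r^{d-2})$. ∎

## 5. Shape of the eigenfunction

We keep the notation of Section 4 and put
$$f=v-\Phi^+,\qquad F=\mathbf 1_{\{v>0\}}\nabla(v-\Phi),\qquad\lambda'=\lambda-\lambda_R.$$
Then $|f|\le2h$ and $|\lambda'|\le ChR^{-3}$.

### 5.1. Linearization

**Lemma 5.1.** $\int_Z|F|^2\le Ch^2r^{d-2}+Kr^{d-1}$.

*Proof.* Every Lipschitz function $g\ge0$ satisfies
$$\begin{aligned}|\nabla g|^2-\lambda_Rg^2+\mathbf 1_{\{g>0\}}={}&2\operatorname{div}(g\nabla\Phi)+\mathbf 1_{\{g>0\}}|\nabla(g-\Phi)|^2\\&+\mathbf 1_{\{g>0\}}\big[1-|\nabla\Phi|^2+\lambda_R\Phi^2-\lambda_R(g-\Phi)^2\big].\end{aligned}$$
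Let $\zeta$ be a cutoff on the scale $r$ that equals $1$ on $Z$, and take
$$g=v\wedge(\Phi+\bar h(1-2\zeta))^+.$$
By Lemma 3.6(c), $g=v$ where $\zeta=0$, and $g<v$ on $Z\cap\{v>0\}$.

The sets $\{v>0\}$ and $\{g>0\}$ differ only within distance $Ch$ of the sphere, where $1-|\nabla\Phi|^2+\lambda_R\Phi^2=O(h/R)$. Also $|\nabla(g-\Phi)|\le Ch/r$ on $\{0<g<v\}$. Subtracting the identities for $v$ and $g$ therefore gives
$$J(v)-J(g)\ge\int_Z|F|^2-Ch^2r^{d-2}.$$
Now apply Lemma 3.3 with $b=2\bar h$. ∎

Let $\beta=-\Phi''(R')/\Phi'(R')$, the derivatives being radial. Then $\beta=(d-1+o(1))/R$. Define
$$\mathfrak a(\zeta)=\int_{B'}(\nabla f\cdot\nabla\zeta-\lambda_Rf\zeta-\lambda'\Phi\zeta)+\beta\int_{\partial B'}f\zeta.$$
The next lemma says that $f$ nearly solves a linear Robin problem on every scale.

**Lemma 5.2.** *Let $\zeta$ be smooth and supported in $B(x_0,r)$, with $|\nabla^i\zeta|\le Cr^{-i}$ for $i\le2$. Then*
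$$|\mathfrak a(\zeta)|\le Cr^{d-2}\big(h\sqrt{h/r}+\sqrt{Kh}\big).\tag{5.1}$$
*The same bound holds for every $C/r$-Lipschitz $\zeta$ that vanishes on $\partial B'$ and has support of diameter at most $Cr$.*

*Proof.* We begin with the second assertion. Extend $\zeta$ by zero outside $B'$. Test the eigenvalue equation of $\phi$ with $\zeta(\cdot+y)$, and average over $y\in[0,1)^d$. This gives
$$\Big|\int(\nabla v\cdot\nabla\zeta-\lambda v\zeta)\Big|\le\frac Cr\sum|D^2\phi|+Kr^{d-2},$$
with the sum over sites at bounded distance from $\operatorname{supp}\zeta$. Since $B'$ is trap-free, $\sum1/\delta\le Cr^{d-1}\log R$ over these sites. By (3.1), the right-hand side is at most $Kr^{d-2}$. The integral equals $\mathfrak a(\zeta)-\lambda'\int f\zeta$, so (5.1) follows.

Next let $\eta$ be a displacement and $\Psi=\partial_e\Phi$. Almost everywhere,
$$\partial_ev\,\nabla v=\partial_e\Phi^+\nabla\Phi^++\partial_ef\,\nabla\Phi+\Psi F+O(|F|^2).$$
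Where $\partial_e\eta\ne0$, the functions $v$ and $\Phi^+$ are both positive or both zero. There,
$$|\nabla v|^2-\lambda v^2=|\nabla\Phi^+|^2-\lambda_R(\Phi^+)^2+2\nabla\Phi\cdot\nabla f-2\lambda_R\Phi f-\lambda'(\Phi^+)^2+O(|F|^2+h^2R^{-2}).$$

Insert both expansions into $I(\eta)+\int\eta_0\,dx'$. The terms without $f$, $F$ or $\lambda'$ sum to zero, by the divergence theorem and $|\nabla\Phi|=1$ on the sphere. Integration by parts gives
$$\int\big[(\nabla\Phi\cdot\nabla f-\lambda_R\Phi f)\,\partial_e\eta-\partial_ef\,\nabla\Phi\cdot\nabla\eta\big]=\int f\,\nabla\Psi\cdot\nabla\eta.$$
Corollary 4.2 and Lemma 5.1 now yield
$$\Big|\int(\Psi F-f\nabla\Psi)\cdot\nabla\eta-\lambda'\int\Phi^+\Psi\eta\Big|\le Ch^2r^{d-3}+Kr^{d-2}.$$

Outside $B'$, the integrands live on a set of volume at most $Chr^{d-1}$. By the Cauchy–Schwarz inequality and Lemma 5.1, this part is bounded by the right-hand side of (5.1). The part over $B'$ equals $\mathfrak a(\Psi\eta)$, because $\Delta\Psi=-\lambda_R\Psi$ and $\partial_n\Psi=-\beta\Psi$ on $\partial B'$.

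So (5.1) holds for $\Psi\eta$. Given $\zeta$, choose $\eta_0$ such that $\Psi\eta=\zeta$ on $\partial B'$, and apply the second assertion to $\zeta-\Psi\eta$. ∎

### 5.2. Proof of Proposition 2.2

Suppose that $h>h_0$ along a sequence of stable configurations with $R\to\infty$. Then $\|f\|_\infty=(1+o(1))h$. We pass to subsequences freely.

**Step 1.** *The functions $f(R'\cdot)/h$ tend to zero weak-$*$ on the unit ball.*

Let $f_\infty$ be their limit, and let $b=\lim\lambda'R^3/h$. By a partition of unity and Lemma 5.2, $\mathfrak a(\zeta(\cdot/R'))=o(hR^{d-2})$ for each smooth $\zeta$. Hence
$$\int f_\infty(-\Delta\zeta-j^2\zeta)=b\int\Phi_1\zeta$$
whenever $\partial_n\zeta+(d-1)\zeta=0$ on the unit sphere. Thus $f_\infty$ solves $(-\Delta-j^2)f_\infty=b\Phi_1$ with this Robin condition. By Lemma 3.5,
$$\int f_\infty\Phi_1=0,\qquad\int f_\infty\nabla\vartheta=0.\tag{5.2}$$

Expand $f_\infty$ in spherical harmonics. The functions $\partial_i\Phi_1$ are Robin eigenfunctions of degree one with eigenvalue $j^2$, and their radial profile has constant sign. So $j^2$ is the lowest eigenvalue in degree one, and it lies below the spectrum in all higher degrees. The nonradial part of $f_\infty$ is therefore a combination of the $\partial_i\Phi_1$. It vanishes by (5.2).

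The radial part has the form $b_1\Phi_1+b_2\,y\cdot\nabla\Phi_1$. The boundary condition gives $b_1+b_2=0$, while (5.2) gives $b_1=db_2/2$. Hence $f_\infty=0$.

**Step 2.** *Averages of $f$ at the boundary are small.*

For $x_0\in\partial B'$ put
$$\mathfrak m(r)=r^{-d}\int_{B'}f(x)\,\vartheta\Big(\frac{x-x_0}r\Big)dx.$$
By Newton's theorem, there is a radial $\zeta_0\in C_c^\infty(B(0,1))$ with $\Delta\zeta_0=2^d\vartheta(2\,\cdot)-\vartheta$. The function $\zeta=\zeta_0((\cdot-x_0)/r)$ satisfies $|\partial_n\zeta|\le C/R$ on $\partial B'$. Integrating by parts in (5.1), we get
$$|\mathfrak m(r/2)-\mathfrak m(r)|\le C\big(h\sqrt{h/r}+\sqrt{Kh}+hr/R\big).$$

Sum over dyadic scales between $Mh$ and $\varepsilon R$. At the top scale, $\mathfrak m=o(h)$ by Step 1. Also $\sqrt{Kh}\log R=o(h)$. Letting $\varepsilon\downarrow0$ gives, for every large fixed $M$ and uniformly in $x_0$,
$$\limsup|\mathfrak m(Mh)|/h\le CM^{-1/2}.\tag{5.3}$$

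**Step 3.** *Blow-up on the scale $h$.*

On the lattice, $|\Delta(\phi-\Phi)|\le ChR^{-2}$ in $B'$. By interior estimates and Step 1, $f=o(h)$ uniformly in $B(0,(1-\varepsilon)R)$ for each $\varepsilon>0$. On the remaining annulus of $B'$, apply the maximum principle with the barrier $Ch(1-|x|^2/R^2)$. It shows that $|f|\ge h/2$ at some point within distance $Ch$ of a point $x_0\in\partial B'$.

The functions $\Phi(x_0+h\,\cdot)/h$ converge to $\ell(y)=C_1-n\cdot y$ for some unit vector $n$. By Lemma 3.4, $v(x_0+h\,\cdot)/h$ converges to a minimizer $v_\infty$ in $\mathbb R^d$, and
$$(\ell-C_1)^+\le v_\infty\le(\ell+C_1)^+.$$
Apply (F) to $v_\infty(y_0+s\,\cdot)/s$, where $y_0$ is a free boundary point, and let $s\to\infty$. We obtain $v_\infty=(\ell+b_*)^+$ for a constant $b_*$.

By the choice of $x_0$, we have $\frac12\le|b_*|\le1$. Thus $\mathfrak m(Mh)/h\to b_*/2$ for every $M$. This contradicts (5.3). ∎

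## 6. Conditioning on the eigenvalue

In this section we prove Proposition 2.3. Put $y_R=m\lambda_R$. The function $G$ is upper semicontinuous and has a maximizer $y_0$, which is $0$-supported. Propositions 2.1 and 2.2(iii) give
$$|y_0-y_R|\le K_0R^{d-1},\tag{6.1}$$
with $K_0$ a power of $\log R$.

Let $M$ and $x_1\ge(4M)^{d-1}$ be powers of $\log R$, to be chosen in this order. Define
$$\Theta(x)=M\int_0^x\big((4M)^{d-1}+s\big)^{\gamma-1}ds.$$
This is a concave tolerance with $\Theta'\le1/4$. Put $y_1=y_R-x_1$, and let $y_*$ maximize $G(y)-\Theta(|y-y_1|)$. Since $\Theta$ is subadditive, $y_*$ is $\Theta$-supported. Moreover,
$$x_*:=|y_*-y_1|\le|y_0-y_1|\le2K_0R^{d-1}.$$

We claim that $x_*\le x_1$. Suppose not. By Proposition 2.1, some configuration has $m\lambda\le y_*$ and satisfies (2.2) with $E=y_*/m$. It is $2\Theta$-stable. We may take $\Lambda=L$ for it, *whatever the value of $M$*.

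Define
$$T(x)=x+\Theta(|y_*+x-y_1|)-\Theta(x_*).$$
The slope of $T$ lies in $[3/4,5/4]$, and $T''\le-cMx_*^{\gamma-2}$ on $(-x_*,x_*)$. Hence
$$T^{-1}(n)+T^{-1}(-n)\ge cMx_*^{\gamma-2}n^2,\qquad0\le n\le x_*/2.\tag{6.2}$$
By (2.2) and the maximality of $y_*$, every compatible $\psi$ satisfies $T(m\mathcal R(\psi)-y_*)\ge V-L(1+\mathfrak c)/2$. Therefore
$$Q(\psi)\ge\frac{\|\psi\|_2^2}m\big[T^{-1}(V)-L(1+\mathfrak c)\big].\tag{6.3}$$

Take $r=c\,(x_*^{1/(d-1)}\wedge R)$ with $c$ small. Since $h=h_0$ by Section 5, we have $r\ge\bar h$ if $x_1$ is large enough, depending on $M$. Apply Lemma 4.1 with $\eta_0=1$ on a ball of radius $r$. Then $cr^{d-1}\le n_s\le x_*/2$ and $x_*\le CK_0r^{d-1}$.

Add (6.3) for $\psi_s^+$ and $\psi_s^-$, and integrate over $s$. The terms $\pm I(\eta)$ in (4.1) cancel, and (6.2) gives
$$cMK_0^{-2}r^{d-2}\le L^Cr^{d-2}.$$
The exponent $C$ does not depend on $M$. So the inequality is false for $M=K_0^2L^{C+1}$, which proves the claim.

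Thus $y_R-2x_1\le y_*\le y_R$. Since $\Pi$ is nondecreasing, $G(y_*)\le G(y_R)+2x_1$. So $y_R$ is $(\Theta+3x_1)$-supported. The bound on $\max G-G(y_R)$ follows from (6.1). ∎

## 7. The surface term

In this section we prove Theorem 1.2. Since the boundary layer is thin, it can be cut into independent and almost flat patches.

### 7.1. Patches

For a function $g$ on the lattice, put $\mu_g=\Delta(g^+)-\mathbf 1_{\{g>0\}}\Delta g$. This vanishes except next to a sign change of $g$. For a cube $D$ of side $r$, define
$$\mathfrak e(D,g)=\min_f\Big\{\mathcal E(f)-\sum_D\mu_g\,(g^++2f)\Big\},\qquad\mathcal Z(D,g)=p^{-|D\cap\{g>0\}|}\big\langle e^{-\nu\mathfrak e(D,g)}\big\rangle.$$
The minimum is over all $f$ that vanish outside $D$ and on its faces, and equal $-g^+$ on $\mathcal O\cap D$. It is $+\infty$ if there is no such $f$.

Below, $|g|\le Cr$ and $|\nabla g|\le C$ near $D$. Comparison with $f=-g^+\mathbf 1_{\mathcal O\cap D}$, and the bound $\|f\|_\infty^2\le r\mathcal E(f)$, show that finite minima, their minimizers and $|\log\mathcal Z|$ are all bounded by $r^C$.

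Let $r$ be a small positive power of $R$. Fix $z\in[0,r)^d$ and write $\Phi$ for $\Phi_R(\cdot-z)$. Expanding the square gives, for $\psi=\Phi^++f$,
$$\mathcal E(\psi)-\lambda_R\|\psi\|_2^2=\mathcal E(f)-\sum\mu_\Phi(\Phi^++2f)+O\big(R^{d-2}+R^{-3}\|f\|_1+R^{-2}\|f\|_2^2\big),\tag{7.1}$$
where the sum is over sites within distance $1$ of $\partial B(z,R)$.

Tile the lattice by the cubes $x+D_0$, where $x\in r\mathbb Z^d$ and $D_0=\{0,\dots,r-1\}^d$. Call such a cube a *patch* if $\big||x-z|-R\big|\le2dr$. Call the other cubes in $B(z,R)$ *inner*. Put
$$\Sigma(z)=-\nu m\lambda_R-\nu|B(z,R)\cap\mathbb Z^d|+\sum_{\text{patches }D}\log\mathcal Z(D,\Phi).$$

**Lemma 7.1.**
$$\log\langle e^{-t\lambda}\rangle=r^{-d}\int_{[0,r)^d}\Sigma(z)\,dz+O\big(Kr^{-1/3}R^{d-1}+r^CR^{d-2}\big).\tag{7.2}$$

*Proof. Lower bound.* Require the inner cubes to be trap-free and all patch minima to be finite. Let $f$ be the sum of the patch minimizers. Then $\psi=\Phi^++f$ vanishes on $\mathcal O$, and $\|\psi\|_2^2=m(1+O(r^C/R))$. By (7.1),
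$$m(\lambda-\lambda_R)\le\sum_D\mathfrak e(D,\Phi)+r^CR^{d-2}.$$
Independence gives $\log\langle e^{-t\lambda}\rangle\ge\Sigma(z)-r^CR^{d-2}$.

*Upper bound.* By (2.3) and translation invariance, we may restrict to regular configurations with center within $\sqrt d$ of $z$. This costs a factor $2N^d$. After doubling $h_*$, we may take the center to be $z$. Put $f=\phi-\Phi^+$. Proposition 2.2 and (7.1) give $|f|\le K$ and $\mathcal E(f)\le KR^{d-1}$.

Let $\zeta$ vanish outside the patches and on their faces, and rise linearly to $1$ over the distance $r^{2/3}$ inside each patch. Then $\mathcal E(\zeta)\le Cr^{-2/3}R^{d-1}$. Hence
$$\mathcal E(\zeta f)\le\mathcal E(f)+Kr^{-1/3}R^{d-1}.$$

Let $W_z$ be the set of sites within $h_*$ of the sphere at which $\zeta<1$. Let $\xi'$ be $\xi$ with the traps in $W_z$ removed. For $\xi'$, the function $\zeta f$ is admissible in every patch. So
$$\sum_D\mathfrak e(D,\Phi)(\xi')\le m(\lambda-\lambda_R)+Kr^{-1/3}R^{d-1}+K|W_z|.$$
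The inner cubes are trap-free, and the law of $\xi'$ has density at most $p^{-|W_z|}$. Therefore
$$\log\langle e^{-t\lambda}\rangle\le\Sigma(z)+Kr^{-1/3}R^{d-1}+K|W_z|.$$
The average of $|W_z|$ over $z$ is at most $Kr^{-1/3}R^{d-1}$. ∎

### 7.2. Proof of Theorem 1.2

The average of $|B(z,R)\cap\mathbb Z^d|$ over $z$ is $\omega_dR^d$. The average of the sum over patches is
$$r^{-d}\int_{||y|-R|\le2dr}\log\mathcal Z(D_0,\Phi_R(y+\cdot))\,dy.$$

Write $y=(R-b)n$ with $|n|=1$. Near $D_0$ we have $\Phi_R(y+x)=b-n\cdot x+O(r^2/R)$. Except for a set of $b$ of measure $O(r^{d+2}/R)$, these two functions have the same signs on $D_0$ and its neighbors. Their values of $\log\mathcal Z$ then differ by at most $r^C/R$, as one sees by adjusting the minimizers at the traps. So the last display equals $R^{d-1}(\sigma_r+O(r^C/R))$, where
$$\sigma_r=r^{-d}\int_{|n|=1}\int_{|b|\le2dr}\log\mathcal Z(D_0,\,x\mapsto b-n\cdot x)\,db\,dn.\tag{7.3}$$

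By (7.2),
$$R^{1-d}\Big(\log\langle e^{-t\lambda}\rangle+\Big(1+\frac d2\Big)\nu\omega_dR^d\Big)=\sigma_r+O(Kr^{-1/3}+r^C/R).$$
The left-hand side does not depend on $r$, and $\sigma_r$ does not depend on $R$. Taking $R$ to be a large fixed power of $r$, we find $|\sigma_r-\sigma_{r'}|\le r^{-1/4}$ for $r\le r'\le2r$ and $r$ large. Hence $\sigma_r=\sigma+O(r^{-1/4})$ for a finite $\sigma$. With (2.4), this proves (1.1) for some $\kappa\in(0,1)$.

To see that $\sigma>0$, require $D_0\cap\{g>0\}$ to be trap-free and take $f=0$. Then $\log\mathcal Z\ge\nu\sum\mu_gg^+$. For the affine functions in (7.3), at a site with $g=s>0$ we have $\mu_g=\sum_i(|n_i|-s)^+$. Therefore
$$\sigma\ge\frac\nu6\int_{|n|=1}\sum_i|n_i|^3\,dn>0.$$

By (2.3) and Proposition 2.3, uniformly in the admissible $N$,
$$\log\Pi(\lambda_R)=-\nu\omega_dR^d+\sigma R^{d-1}+O(R^{d-1-\kappa}).\tag{7.4}$$
Finally,
$$N^{-2d}\,\Pi(E-CN^{-2})\le\mathcal N(E)\le N^d\,\Pi(E+CN^{-2}).$$
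The lower bound follows from Lemma 2.4(a) and Dirichlet bracketing. For the upper bound, delete all cubes of radius $N/8$ with eigenvalue at most $E+CN^{-2}$. By Lemma 2.4(a), no eigenvalue at most $E$ remains, and each deleted site changes the count by at most one. Together with (7.4), this proves (1.2). ∎

## 8. The almost sure picture

We now prove Theorem 1.3. We treat all $t\in[2^i,2^{i+1}]$ together and apply the Borel–Cantelli lemma in $i$. Put
$$\rho=\rho_{2^i},\qquad N=\rho^{15d},\qquad n=2^i/N.$$
Let $R$ be the largest radius with $\Pi(\lambda_R)\ge n^{-d}N^{4d}$, and put $E=\lambda_R$. By (7.4),
$$R=\rho_t+\frac\sigma{d\nu\omega_d}+O(\rho_t^{-\kappa}).\tag{8.1}$$
Proposition 2.3, applied at the radius with eigenvalue $E-1/m$, gives
$$\Pi(E+3/m)\le e^K2^{-id}.\tag{8.2}$$

**Step 1.** *Lower bound on $U(t)$.*

Consider the event that the trap-free cluster of $x$ in $\square_N(x)$ has eigenvalue at most $E+CN^{-2}$. By Lemma 2.4(a), it has probability at least $N^{-2d}\Pi(E)$. By Harris' inequality, requiring in addition that this cluster reach the boundary of $\square_N(x)$ costs only a constant factor. There are $c(n/N)^d$ disjoint such cubes in $\square_n(0)$. So almost surely, for large $i$, both events occur for some $x\in\square_n(0)$.

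We use two facts on supercritical percolation, in their site versions. The radius of a finite cluster has an exponential tail [16, Chapter 8]. Almost surely, the graph distance from $0$ to any sufficiently distant site $x$ of its cluster is at most $C|x|$ [3].

Since $N\gg\log n$, our site $x$ lies in the infinite cluster. Hence a trap-free path of length at most $Cn$ joins $0$ to a maximum point of the local eigenfunction. The walk follows this path with probability at least $e^{-Cn}$. From its endpoint, it survives for time $t$ with probability at least $e^{-t(E+CN^{-2})}$. As $m\ll N$,
$$U(t)\ge e^{-t(E+1/(2m))}.\tag{8.3}$$

**Step 2.** *Construction of $\Gamma_t$.*

Let $D=\square_{2^iN}(0)$. Paths that leave $D$ by time $t$ contribute at most $e^{-t}$ to $U(t)$. Call $x\in D$ *relevant* if $\lambda(\square_{N/8}(x))\le E+3/m$. The cube of side $N$ around a relevant site, viewed as a torus, then has $\lambda\le E+3/m$. By (8.2) and Markov's inequality, there are eventually at most $e^K$ relevant sites.

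Apply Propositions 2.1–2.3 at the radius with eigenvalue $E+3/m$, which is $R+o(1)$. Choose $k$ so large that $|D|\,\Pi(E+3/m)\,e^{-\nu L/3}$ is summable in $i$. This is possible by (8.2).

Then eventually each relevant $x$ has a center $z(x)$ as in Proposition 2.2, and the eigenvalue of its torus is at least $E-K/m$. By Lemma 2.4(b), the ball $B(z(x),R+2h_*)$ meets $\square_{N/8}(x)$. So it stays far from the faces that were identified.

Let $\Gamma_t$ be the set of these centers. It has at most $e^K$ points and satisfies (ii). By Lemma 2.4(a), $\lambda(D)\ge E-K/m$. With (8.1) and (8.3), this proves (iii).

**Step 3.** *Concentration of the mass.*

Expand the solution with zero boundary condition outside $D$ in normalized eigenfunctions. Eigenvalues above $E+1/m$ contribute at most $|D|^{1/2}e^{-t(E+1/m)}$ in $\ell^1$. By (8.3), this is $o(U(t))$.

At most $e^K$ eigenfunctions remain. Indeed, deleting the cubes $\square_{N/8}(x)$ around the relevant sites removes all of their eigenvalues, by Lemma 2.4(a). Each remaining eigenfunction $\psi$ has a coefficient of modulus at most $\|u(t,\cdot)\|_2\le U(t)$.

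If $x$ is not relevant, Lemma 2.4(c) with $g=2/m$ and $\ell=N/8$ gives $|\psi(x)|\le e^{-\sqrt N}$. The total contribution of these sites is negligible, because $\log|D|=O(\rho^d)$.

If $x$ is relevant and lies outside $B(z(x),\rho_t+h_t)$, Lemma 2.4(b),(c) gives $|\psi(x)|\le N^Ce^{-h_t/K}$. There are at most $e^K$ such sites. For large $a$, their total contribution is also $o(U(t))$. This proves (i). ∎

## References

[1] Alt, H. W. and Caffarelli, L. A. (1981). Existence and regularity for a minimum problem with free boundary. *J. Reine Angew. Math.* **325** 105–144.

[2] Antal, P. (1995). Enlargement of obstacles for the simple random walk. *Ann. Probab.* **23** 1061–1101.

[3] Antal, P. and Pisztora, A. (1996). On the chemical distance for supercritical Bernoulli percolation. *Ann. Probab.* **24** 1036–1048.

[4] Berestycki, N. and Cerf, R. (2021). The random walk penalised by its range in dimensions $d\ge3$. *Ann. H. Lebesgue* **4** 1–79.

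[5] Biskup, M. and König, W. (2001). Long-time tails in the parabolic Anderson model with bounded potential. *Ann. Probab.* **29** 636–682.

[6] Biskup, M., König, W. and dos Santos, R. S. (2018). Mass concentration and aging in the parabolic Anderson model with doubly-exponential tails. *Probab. Theory Related Fields* **171** 251–331.

[7] Bolthausen, E. (1994). Localization of a two-dimensional random walk with an attractive path interaction. *Ann. Probab.* **22** 875–918.

[8] Brasco, L., De Philippis, G. and Velichkov, B. (2015). Faber–Krahn inequalities in sharp quantitative form. *Duke Math. J.* **164** 1777–1831.

[9] David, G. and Toro, T. (2015). Regularity of almost minimizers with free boundary. *Calc. Var. Partial Differential Equations* **54** 455–524.

[10] De Silva, D. (2011). Free boundary regularity for a problem with right hand side. *Interfaces Free Bound.* **13** 223–238.

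[11] Ding, J., Fukushima, R., Sun, R. and Xu, C. (2020). Geometry of the random walk range conditioned on survival among Bernoulli obstacles. *Probab. Theory Related Fields* **177** 91–145.

[12] Ding, J., Fukushima, R., Sun, R. and Xu, C. (2021). Distribution of the random walk conditioned on survival among quenched Bernoulli obstacles. *Ann. Probab.* **49** 206–243.

[13] Ding, J. and Xu, C. (2020). Localization for random walks among random obstacles in a single Euclidean ball. *Comm. Math. Phys.* **375** 949–1001. arXiv:1807.08168.

[14] Donsker, M. D. and Varadhan, S. R. S. (1979). On the number of distinct sites visited by a random walk. *Comm. Pure Appl. Math.* **32** 721–747.

[15] Gärtner, J., König, W. and Molchanov, S. (2007). Geometric characterization of intermittency in the parabolic Anderson model. *Ann. Probab.* **35** 439–499.

[16] Grimmett, G. (1999). *Percolation*, 2nd ed. Springer, Berlin.

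[17] Lubensky, T. C. (1984). Fluctuations in random walks with random traps. *Phys. Rev. A* **30** 2657–2665.

[18] Povel, T. (1999). Confinement of Brownian motion among Poissonian obstacles in $\mathbb R^d$, $d\ge3$. *Probab. Theory Related Fields* **114** 177–205.

[19] Sznitman, A.-S. (1998). *Brownian Motion, Obstacles and Random Media*. Springer, Berlin.

[20] Velichkov, B. (2023). *Regularity of the One-phase Free Boundaries*. Springer, Cham.
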